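# On the Extreme Eigenvalues of Wishart-type Matrices Sampled from a Frame

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $v_1,\dots,v_n$ be an equal-norm Parseval frame of $\mathbb C^d$, with $\alpha=d/n$ and $\mu=\max_{i\ne j}|v_i^*v_j|$. Keep each vector independently with probability $p$, and let $X$ be the sum of $v_jv_j^*$ over the vectors kept. For $p$ and $\alpha$ bounded away from $0$ and $1$, we show that with high probability all eigenvalues of $X$ other than $0$ and $1$ lie within $C(\mu\log n)^{2/3}$ of the interval with endpoints
$$\lambda_\pm=\Big(\sqrt{p(1-\alpha)}\pm\sqrt{\alpha(1-p)}\Big)^2 .$$
Both endpoints are attained when $\mu\log n\to0$, and this condition is of the optimal order. This proves the limit in Tropp's quartercircle conjecture on random submatrices of the Fourier matrix, and the convergence of extreme eigenvalues predicted by Haikin, Zamir and Gavish. The proof compares trace moments with those of a homogeneous model. We then extend the Bai–Yin theorem to isotropic random vectors with dependent coordinates, assuming only concentration of the length and moment bounds on one-dimensional marginals.

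## 1 Introduction

The extreme eigenvalues of a sum of independent rank-one matrices govern the accuracy of covariance estimation, the conditioning of random subdictionaries, and the stability of analog codes under erasures. When the underlying vectors have i.i.d. coordinates, their limits are given by the Bai–Yin theorem [29, 3]. Much less is known when the vectors have a rigid structure and the only randomness is in which of them are observed.

Specifically, let $V=[v_1,\dots,v_n]\in\mathbb C^{d\times n}$ be a Parseval frame, that is, $VV^*=I_d$, and let $P=V^*V$. Let $\xi_1,\dots,\xi_n$ be independent Bernoulli$(p)$ variables, and put
$$\Omega=\{j:\xi_j=1\},\qquad X=\sum_{j=1}^n\xi_jv_jv_j^*,\qquad \alpha=\frac dn,\qquad \mu=\max_{i\neq j}|P_{ij}| .$$
The nonzero eigenvalues of $X$ are those of the principal submatrix $P_\Omega$. If $V$ is Haar distributed, the limiting spectrum is Wachter's MANOVA law [27], whose continuous part has the edges $\lambda_\pm$ above, and there are no outliers [10].

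Several structured frames are believed to behave in the same way. Tropp [22] conjectured a *quartercircle law*: for $\delta\le1/2$, a random $\delta n\times\delta n$ submatrix of the unitary Fourier matrix has expected norm at most $2\sqrt{\delta(1-\delta)}$, with equality in the limit. Haikin, Zamir and Gavish [16] predicted from experiments that random subsets of equiangular tight frames, and of several related frames, have MANOVA spectra, including the extreme eigenvalues. The empirical distribution was identified by Farrell [12], by Magsino, Mixon and Parshall [18], and by Kunisky [17]. Kunisky also gave a sufficient condition for convergence of the largest eigenvalue and verified it in the Haar case. To the best of our knowledge, the edges have remained open for the Fourier matrix and for equiangular frames.

General inequalities do not locate these edges. For equal-norm frames, the matrix Bernstein inequality and Tropp's bound for random submatrices [24] give
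$$\mathbb E\|X-pI\|\lesssim\sqrt{p\alpha\log d}+\alpha\log d,\qquad \mathbb E\|P_\Omega-\alpha I\|\lesssim p+\sqrt{p\alpha\log n}+\mu\log n .$$
Both are vacuous for fixed $p$ and $\alpha$. The random paving theorems [6, 23] avoid the logarithm but lose the constants. The intrinsic freeness and Gaussian comparison theorems [4, 7, 26] require the summands to be small relative to the sum, whereas here they are of the same order. Interlacing polynomials produce the constant $\lambda_+$, but only for some subset [20].

Our argument has a parallel in the method of Cai, Han and Zhang [8], which builds on Bandeira and van Handel [2]. They expand the $q$-th trace moment of a heteroskedastic Wishart-type matrix over cycles, sort the cycles by shape, and compare each shape with a homoskedastic model. The price is that the column variance $\sigma_C^2$ is enlarged to about $\sigma_C^2+(q-1)\sigma_*^2$, where $\sigma_*^2$ is the largest entry variance. Their comparison uses that every cycle has nonnegative weight, which fails for a frame. In Theorem 3.1, whose statement is modeled on their comparison, we use a coarser notion of shape and bound its contribution by operator norms. Our analogue of the enlarged parameter is
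$$\overline\alpha_q=\max_{1\le |S|\le q}\lambda_{\max}(P_S),$$
which is at most $\alpha+(q-1)\mu$ for equal-norm frames.

Section 2 shows that the spectrum of $X$ essentially lies in the range of the MANOVA law with parameters $(p,\overline\alpha_q)$, once $q\gg\log d$. Thus the subframes of logarithmic size control a random subframe of linear size. Section 2.3 gives matching lower bounds.

Section 3 treats unequal sampling probabilities and i.i.d. columns. For an isotropic vector $Y$ with $|Y|^2/d\to1$, we obtain the lower Bai–Yin limit from $2+\eta$ moments of the one-dimensional marginals. The upper limit follows from uniformly integrable fourth moments and a tail condition on $|Y|$. Under assumptions on the marginals, Tikhomirov [21] obtained the correct order of $\|\widehat\Sigma-I\|$, with an unspecified constant, from $4+\eta$ moments. The exact limits of Chafaï and Tikhomirov [9] and of Yaskov [28] assume concentration of the projections of $Y$ onto subspaces. We assume it only for the whole space.

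Section 4 applies these results to equiangular frames, Fourier submatrices and random product states. We do not prove the finite-$n$ inequality in Tropp's conjecture, nor the convergence rates predicted in [16].

## 2 Main Results

We write $[n]=\{1,\dots,n\}$, $|\cdot|$ for the Euclidean norm, $\|\cdot\|$ for the spectral norm, and $\operatorname{sp}(M)$ for the spectrum. For $S\subset[n]$, $V_S$ consists of the columns in $S$, and $P_S=V_S^*V_S$. Together with $\overline\alpha_q$ we use
$$\underline\alpha_q=\min_{1\le|S|\le q}\lambda_{\min}(P_S),\qquad \Delta_q=\overline\alpha_q-\underline\alpha_q .$$
Since $\operatorname{tr}P=d$, we have $\underline\alpha_q\le d/n\le\overline\alpha_q$. For equal-norm frames, Gershgorin's theorem gives $\Delta_q\le2(q-1)\mu$.

For $p=\sin^2\theta$ and $a=\sin^2\phi$ with $\theta,\phi\in[0,\pi/2]$, set
$$\lambda_\pm(p,a)=\sin^2(\theta\pm\phi)=\big(\sqrt{p(1-a)}\pm\sqrt{a(1-p)}\big)^2,$$
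$$\mathcal I(p,a)=\Big[\sin^2\big((\theta-\phi)\vee0\big),\ \sin^2\big((\theta+\phi)\wedge\tfrac\pi2\big)\Big].$$
This is the convex hull of the support of the MANOVA law. Its left endpoint is $\lambda_-$ when $a\le p$, and its right endpoint is $\lambda_+$ when $p+a\le1$.

### 2.1 Spectrum of a sampled frame

The first theorem holds for every Parseval frame.

**Theorem 2.1 (Spectral bound for a sampled frame).** *Let $p\in(0,1)$, let $q\ge1$ be an integer, and let $[l,u]=\mathcal I(p,\overline\alpha_q)$. For every $\epsilon>0$,*
$$\mathbb P\Big\{\operatorname{sp}(X)\subset\big[\,l-\epsilon(u-l),\ u+\epsilon(u-l)\,\big]\Big\}\ \ge\ 1-4d\,(1+2\sqrt\epsilon)^{-2q}.$$

The MANOVA law may have atoms at $0$ and $1$. Passing to complements excludes eigenvalues in the gaps next to them.

**Corollary 2.2 (Absence of outliers).** *Suppose $p,\alpha\in[c,1-c]$. Let $\lambda_\pm=\lambda_\pm(p,\alpha)$ and $r=\epsilon+C\Delta_q$, where $C$ depends only on $c>0$. With probability at least $1-12n(1+2\sqrt\epsilon)^{-2q}$:*

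- *(a) if $p+\alpha\le1$, then $\lambda_{\max}(X)\le\lambda_++r$;*
- *(b) if $p\ge\alpha$, then $\lambda_{\min}(X)\ge\lambda_--r$;*
- *(c) if $p\le\alpha$, then $\lambda_{\min}(P_\Omega)\ge\lambda_--r$;*
- *(d) in all cases, $\operatorname{sp}(X)\subset\{0,1\}\cup[\lambda_--r,\lambda_++r]$.*

*If the frame has equal norms and $\mu\log n\le1$, then (a)–(d) hold with $r=C(\mu\log n)^{2/3}$, with probability at least $1-n^{-10}$.*

### 2.2 Proof of Theorem 2.1

The main step is the following lemma, proved in Section 5.1.

**Lemma 2.3 (Moment comparison).** *For every real polynomial $g$ of degree at most $q$,*
$$\mathbb E\operatorname{tr}g(X)^2\le d\max_{x\in\mathcal I(p,\overline\alpha_q)}g(x)^2 .$$

**Remark 2.4 (Proof idea of Lemma 2.3).** Consider the expansion over cycles
$$\mathbb E\operatorname{tr}(X-pI)^{2q}=\sum_{j_1,\dots,j_{2q}}\mathbb E\Big[\prod_{t=1}^{2q}(\xi_{j_t}-p)\Big]\,P_{j_1j_2}P_{j_2j_3}\cdots P_{j_{2q}j_1}.$$
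A column must be visited at least twice for a cycle to contribute. At any moment, therefore, at most $q$ columns have been visited and are still to be revisited. We track such columns by expanding in the product basis of $L^2(\xi)$, and call the sequence of their numbers the shape. Each step then involves only the Gram matrix of at most $q$ columns and the frame operator of the others. Bounding the steps separately gives the shape-by-shape comparison of Theorem 3.1. Using that the two groups of columns together resolve the identity gives the exact MANOVA edges.

The representation of Bernoulli variables by creation and annihilation operators is classical [19], and its use for norm bounds goes back to free probability [15]. Fock spaces were recently applied to matrix concentration in [5]. For $d=1$ and equal weights, our estimate is the familiar bound on the zeros of Krawtchouk polynomials; see [14]. The Chebyshev polynomials below are used as in [13].

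*Proof of Theorem 2.1.* Take $g(x)=T_q\big((2x-u-l)/(u-l)\big)$, where $T_q$ is the Chebyshev polynomial. Then $|g|\le1$ on $[l,u]$, so Lemma 2.3 gives $\mathbb E\operatorname{tr}g(X)^2\le d$. Outside the enlarged interval, the argument $z$ of $T_q$ satisfies $|z|\ge1+2\epsilon$. There
$$|T_q(z)|\ge\tfrac12\big(|z|+\sqrt{z^2-1}\big)^q\ge\tfrac12(1+2\sqrt\epsilon)^q .$$
Markov's inequality completes the proof. ∎

### 2.3 Lower bounds

To see that the edges are attained, we compare moments of fixed order from both sides. Let $\mathcal J_{p,a}$ be the Jacobi matrix on $\ell^2(\{0,1,\dots\})$ with diagonal $(p,b,b,\dots)$ and off-diagonal $(\gamma,\gamma\sqrt{1-a},\gamma\sqrt{1-a},\dots)$, where
$$b=p+(1-2p)a,\qquad\gamma=\sqrt{p(1-p)a}.$$
Its spectral measure $\nu_{p,a}$ at $e_0$ is the MANOVA law. We only need that, for $p,a\in(0,1)$,
$$\operatorname{supp}\nu_{p,a}\supset\big[\,b-2\gamma\sqrt{1-a},\ b+2\gamma\sqrt{1-a}\,\big]=[\lambda_-(p,a),\lambda_+(p,a)].\tag{2.1}$$
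This holds because $e_0$ is cyclic and $\mathcal J_{p,a}$ is a finite-rank perturbation of a constant Jacobi matrix.

**Lemma 2.5 (Moments of fixed order).** *Suppose $(1-\delta)a\le\underline\alpha_k\le\overline\alpha_k\le(1+\delta)a$ for some $a\in(0,1)$ and $\delta\in[0,1]$. Then, with $C_k$ depending only on $k$,*
$$\Big|\frac1d\,\mathbb E\operatorname{tr}X^k-\int x^k\,d\nu_{p,a}\Big|\le C_k\,\delta\,(p+a)^k .$$

**Theorem 2.6 (Convergence of the edges).** *Consider Parseval frames with $n\to\infty$ and $d/n\to\alpha\in(0,1)$, and sampling probabilities tending to $p\in(0,1)$. Suppose $\Delta_q\to0$ for some $q=q_n$ with $q/\log n\to\infty$. Then, in probability, $\operatorname{sp}(X)\setminus\{0,1\}$ converges to $[\lambda_-,\lambda_+]$ in Hausdorff distance, and*
$$\lambda_{\max}(X)\to\lambda_+\ \ (p+\alpha\le1),\qquad\lambda_{\min}(X)\to\lambda_-\ \ (p\ge\alpha),\qquad\lambda_{\min}(P_\Omega)\to\lambda_-\ \ (p\le\alpha).$$
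*The same holds if $\Omega$ is a uniformly random set of prescribed size $(p+o(1))n$. For equal-norm frames, the hypothesis holds whenever $\mu\log n\to0$.*

The scale $1/\log n$ cannot be improved. The example combines the Dirac comb [11] with a block construction of the kind used in [23].

**Proposition 2.7 (Optimality of the coherence condition).** *For each $p\in(0,1/2)$ there are equal-norm Parseval frames with $\alpha=1/2$ and $\mu\log n\to\log(1/p)$ for which $\mathbb P\{\lambda_{\max}(X)=1\}\to1$, although $\lambda_+(p,1/2)<1$.*

The proofs are given in Section 5.1.

## 3 Extensions

### 3.1 Heteroskedastic sampling

Now let $V\in\mathbb C^{d\times n}$ be arbitrary, let $\xi_j\sim\text{Bernoulli}(p_j)$ be independent with $p_j\in(0,1)$, and put $Z=V\operatorname{diag}(\xi)$. Define
$$\sigma_R^2=\|\mathbb EZZ^*\|,\qquad\sigma_C^2=\max_{|S|\le q}\|V_S\|^2 .$$
Let $\mathcal M$ be the Jacobi matrix with diagonal $(0,\sigma_C^2,\sigma_C^2,\dots)$ and constant off-diagonal $\sigma_C\sigma_R$. Its spectral measure at $e_0$ is a centered Marchenko–Pastur law. This is the limiting spectrum of $HH^*-\mathbb EHH^*$ for a homoskedastic matrix $H$ whose column and row variance sums are $\sigma_C^2$ and $\sigma_R^2$.

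**Theorem 3.1 (Comparison with the homoskedastic Wishart model).** *For every integer $q\ge1$,*
$$\mathbb E\operatorname{tr}(ZZ^*-\mathbb EZZ^*)^{2q}\le d\,(\mathcal M^{2q})_{00}\le d\,(2\sigma_C\sigma_R+\sigma_C^2)^{2q}.$$
*Hence $\|ZZ^*-\mathbb EZZ^*\|\le(1+\epsilon)(2\sigma_C\sigma_R+\sigma_C^2)$ with probability at least $1-d(1+\epsilon)^{-2q}$.*

The leading expression is the one found in [8] for independent entries. Here each column is a random multiple of a fixed vector.

### 3.2 Sample covariance matrices with dependent coordinates

For each $d$, let $Y\in\mathbb C^d$ be a random vector with $\mathbb EYY^*=I_d$, and let $Y_1,Y_2,\dots$ be independent copies. Put
$$\widehat\Sigma=\frac1N\sum_{i=1}^NY_iY_i^*,\qquad d\to\infty,\quad d/N\to y\in(0,\infty).$$

**Theorem 3.2 (Bai–Yin limits from one-dimensional marginals).** *Suppose that $|Y|^2/d\to1$ in probability, and that $\mathbb E|u^*Y|^{2+\eta}\le\kappa$ for all unit vectors $u$, where $\eta,\kappa>0$ do not depend on $d$.*

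*(i) In probability, the empirical spectral distribution of $\widehat\Sigma$ converges to the Marchenko–Pastur law with ratio $y$, and $\lambda_{\min}(\widehat\Sigma)\to(1-\sqrt y)_+^2$.*

*(ii) Suppose also that the variables $|u^*Y|^4$ are uniformly integrable over all $d$ and unit $u$, and that $d\,\mathbb P\{|Y|^2>(1+\epsilon)d\}\to0$ for every $\epsilon>0$. Then $\lambda_{\max}(\widehat\Sigma)\to(1+\sqrt y)^2$ in probability.*

**Remark 3.3.** If the coordinates are i.i.d. from a fixed centered law with finite fourth moment, truncation shows that $|u^*Y|^4$ and $(|Y|^2-d)^2/d$ are uniformly integrable. Theorem 3.2 thus contains the classical theorem, with convergence in probability. The exponent $4$ in (ii) cannot be lowered even in that case.

The proof regards the sample as a random subset of a slightly larger sample, which is nearly a tight frame.

**Lemma 3.4 (Oversampling).** *Let $n=N\lceil\log^2d\rceil$. Suppose there are $\delta_d\to0$ and a set $G\subset[n]$, depending on $Y_1,\dots,Y_n$, such that with probability tending to one,*
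$$|G|\ge(1-\delta_d)n,\qquad\Big\|\frac1n\sum_{i\in G}Y_iY_i^*-I\Big\|\le\delta_d,$$
$$\max_{i\in G}\Big|\frac{|Y_i|^2}d-1\Big|\le\delta_d,\qquad\max_{i\ne j\in G}|Y_i^*Y_j|\le\frac d{\log^3d}.$$
*Then the conclusions of Theorem 3.2(i) hold. If $G=[n]$, the conclusion of Theorem 3.2(ii) holds too.*

To check the second condition we use the matrix Freedman inequality [25]. For Hermitian $d\times d$ martingale differences $D_i$ with $\|D_i\|\le R$ and $\|\sum_i\mathbb E[D_i^2\mid\mathcal F_{i-1}]\|\le w$ almost surely, it states that
$$\mathbb P\Big\{\Big\|\sum_iD_i\Big\|\ge t\Big\}\le2d\exp\Big(-\frac{t^2/2}{w+Rt/3}\Big).$$
If $M_i$ is adapted, with $0\preceq M_i\preceq2dI$ and $\mathbb E[M_i\mid\mathcal F_{i-1}]\preceq I$, we may take $R=2d$ and $w=2dn$. For $n$ as in Lemma 3.4, this gives
$$\frac1n\Big\|\sum_{i=1}^n\big(M_i-\mathbb E[M_i\mid\mathcal F_{i-1}]\big)\Big\|\to0\quad\text{in probability.}\tag{3.1}$$

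The results of this section are proved in Section 5.2.

## 4 Applications

We begin with the frames considered in [16]. An equiangular tight frame, normalized to be Parseval, has $\mu^2=\alpha(1-\alpha)/(n-1)$. Corollary 2.2 and Theorem 2.6 therefore give the following.

**Corollary 4.1 (Equiangular tight frames).** *The conclusions of Theorem 2.6 hold for every sequence of equiangular tight frames with $d/n\to\alpha\in(0,1)$. Under Bernoulli sampling, with probability at least $1-n^{-10}$ for large $n$, every eigenvalue of $X$ other than $0$ and $1$ is within $Cn^{-1/3}\log^{2/3}n$ of $[\lambda_-(p,d/n),\lambda_+(p,d/n)]$.*

The same holds for unions of a fixed number, at least two, of mutually unbiased bases. As an example, let $Q$ be a symmetric conference matrix of order $n$, such as Paley's. Applying the corollary to $P=\frac12(I+Q/\sqrt{n-1})$ gives $\|Q_\Omega\|/\sqrt n\to2\sqrt{p(1-p)}$ for $p\le1/2$.

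Next we sample both rows and columns.

**Corollary 4.2 (Quartercircle law).** *Let $U$ be an $n\times n$ unitary matrix with $|U_{ij}|\le K/\sqrt n$, where $K$ is fixed. Let $T$ and $\Omega$ be independent uniformly random sets of sizes $(\alpha+o(1))n$ and $(p+o(1))n$, with $p,\alpha>0$ and $p+\alpha\le1$. In probability and in expectation, the largest and smallest singular values of $U_{T\Omega}$ converge to*
$$\sqrt{p(1-\alpha)}+\sqrt{\alpha(1-p)}\qquad\text{and}\qquad\big|\sqrt{p(1-\alpha)}-\sqrt{\alpha(1-p)}\big| .$$
*In particular, for the Fourier matrix and $p=\alpha=\delta\le1/2$, we have $\mathbb E\|U_{T\Omega}\|\to2\sqrt{\delta(1-\delta)}$.*

*Proof.* Let $V$ consist of the rows of $U$ in $T$. It is a Parseval frame, and $P_{ij}=\sum_{t\in T}\overline{U_{ti}}U_{tj}$ has mean $(|T|/n)1_{\{i=j\}}$. By Hoeffding's inequality for sampling without replacement, with probability tending to one all entries of $P$ are within $CK^2\sqrt{\log n/n}$ of their means. Then $\Delta_q\to0$ for $q=\lceil\log^2n\rceil$. Apply Theorem 2.6 conditionally on $T$. The expectations converge because $\|U_{T\Omega}\|\le1$. ∎

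Finally, consider mixtures of random product states. Ambainis, Harrow and Hastings [1] found the limit of the largest eigenvalue when the number of factors is fixed and the local dimension grows. We obtain both edges in every regime, including that of many qubits.

**Corollary 4.3 (Random product states).** *Let $Y=\sqrt d\,x_1\otimes\cdots\otimes x_k$, where the $x_a$ are independent and uniform on the unit sphere of $\mathbb C^m$. Here $m\ge2$ and $k\ge1$ vary arbitrarily subject to $d=m^k\to\infty$. If $d/N\to y\in(0,\infty)$, then in probability*
$$\lambda_{\min}(\widehat\Sigma)\to(1-\sqrt y)_+^2,\qquad\lambda_{\max}(\widehat\Sigma)\to(1+\sqrt y)^2 .$$

*Proof.* We have $\mathbb EYY^*=I$ and $|Y|^2=d$. Moreover,
$$\mathbb E\,\big|Y_1^*Y_2/d\big|^8=\binom{m+3}{4}^{-k}\le d^{-9/4}.$$
Here $\binom{m+3}4\ge m^{9/4}$ holds at $m=2$ and follows by induction, since $1+4/m\ge(1+1/m)^{9/4}$ for $m\ge2$. The probability that some pair in $[n]$ has $|Y_i^*Y_j|>d/\log^3d$ is thus at most $n^2d^{-9/4}\log^{24}d\to0$. By (3.1), Lemma 3.4 applies with $G=[n]$. ∎

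## 5 Additional Proofs

We first fix notation for general $V$ and $p_j$. Put $X=\sum_j\xi_jv_jv_j^*$ and
$$s_j=\sqrt{p_j(1-p_j)},\qquad\chi_j=\frac{\xi_j-p_j}{s_j},\qquad\chi_S=\prod_{j\in S}\chi_j .$$
Let $\mathcal H$ be the space of $\mathbb C^d$-valued functions of $\xi$, with $\langle f,f'\rangle=\mathbb E\,f^*f'$. Each $f\in\mathcal H$ has an orthogonal expansion $f=\sum_Sf_S\chi_S$ with $f_S\in\mathbb C^d$. We call $|S|$ the degree, and write $\mathcal H_q$ for the span of the terms of degree at most $q$. Vectors of $\mathbb C^d$ are identified with constant functions, and $X$ acts on $\mathcal H$ by multiplication. For a polynomial $g$,
$$\mathbb E\operatorname{tr}g(X)=\sum_{i=1}^d\langle e_i,g(X)e_i\rangle.\tag{5.1}$$

Let $\mathcal K$ be the $\ell^2$ space over the pairs $(j,S)$ with $j\notin S$. Define $A,B:\mathcal H\to\mathcal K$ by
$$(Af)(j,S)=v_j^*f_S,\qquad(Bf)(j,S)=v_j^*f_{S\cup\{j\}} .$$
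Grouping the pairs by $S$ for $A$, and by $T=S\cup\{j\}$ for $B$, gives
$$A^*A=\bigoplus_SV_{S^c}V_{S^c}^*,\qquad B^*B=\bigoplus_TV_TV_T^*,\qquad BB^*=\bigoplus_{T\ne\emptyset}V_T^*V_T .\tag{5.2}$$
For $j\notin S$ we have
$$(\xi_j-p_j)\chi_S=s_j\chi_{S\cup\{j\}},\qquad(\xi_j-p_j)\chi_{S\cup\{j\}}=s_j\chi_S+(1-2p_j)\chi_{S\cup\{j\}} .$$
Let $D_1$ and $D_2$ multiply the coordinate $(j,S)$ by $s_j$ and $1-2p_j$, respectively. Then
$$X-\mathbb EX=B^*D_1A+A^*D_1B+B^*D_2B.\tag{5.3}$$
The three terms raise the degree by one, lower it by one, and preserve it. The last two vanish on constants.

We also use a standard consequence of interlacing. For Hermitian $M,M'$ and a function $h$ of total variation $\|h\|_{\rm TV}$,
$$|\operatorname{tr}h(M)-\operatorname{tr}h(M')|\le\|h\|_{\rm TV}\operatorname{rank}(M-M').\tag{5.4}$$

### 5.1 Proofs for Section 2

Here $p_j=p$ and $VV^*=I$. By (5.2) and (5.3),
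$$A^*A+B^*B=I,\qquad X=W^*W,\qquad W=\sqrt p\,A+\sqrt{1-p}\,B.\tag{5.5}$$

*Proof of Lemma 2.3.* Write $p=\sin^2\theta$ and $\overline\alpha_q=\sin^2\phi$. Let $f\in\mathcal H_q$ have norm one. By (5.2),
$$\|Bf\|^2=\sum_{|T|\le q}|V_T^*f_T|^2\le\overline\alpha_q .$$
Thus $\|Bf\|=\sin\psi$ for some $\psi\in[0,\phi]$, and (5.5) gives $\|Af\|=\cos\psi$. By the triangle inequality,
$$\sin(\theta-\psi)\le\|Wf\|\le\sin(\theta+\psi).$$
Therefore $\langle f,Xf\rangle=\|Wf\|^2\in\mathcal I(p,\overline\alpha_q)$. It follows that the compression $X_q$ of $X$ to $\mathcal H_q$ has its spectrum in $\mathcal I(p,\overline\alpha_q)$.

Since $X$ raises the degree by at most one, $X^ke_i=X_q^ke_i$ for $k\le q$. By (5.1),
$$\mathbb E\operatorname{tr}g(X)^2=\sum_{i=1}^d\|g(X)e_i\|^2=\sum_{i=1}^d\|g(X_q)e_i\|^2\le d\max_{\mathcal I(p,\overline\alpha_q)}g^2 .\qquad∎$$

*Proof of Corollary 2.2.* For $\alpha\in[c,1-c]$ and all $a\in[0,1]$, we have $|\arcsin\sqrt a-\arcsin\sqrt\alpha|\le C|a-\alpha|$. So the endpoints of $\mathcal I(p,\overline\alpha_q)$ are within $C\Delta_q$ of those of $\mathcal I(p,\alpha)$. Theorem 2.1 gives (a) and (b).

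The projection $I-P$ is the Gram matrix of a Parseval frame of $\mathbb C^{n-d}$, for which $\overline\alpha_q$ is replaced by $1-\underline\alpha_q$. We apply Theorem 2.1 to this frame twice, with the sets $\Omega$ and $\Omega^c$. If $p\le\alpha$, the first application gives
$$1-\lambda_{\min}(P_\Omega)=\|(I-P)_\Omega\|\le\lambda_+(p,1-\alpha)+r=1-\lambda_-+r,$$
which is (c). If $p+\alpha\ge1$, the second gives
$$1-\lambda_{\min}(P_{\Omega^c})\le\lambda_+(1-p,1-\alpha)+r=\lambda_++r .$$
If $x\ne0$ is an eigenvalue of $X$, it is an eigenvalue of $P_\Omega$. If $x\neq1$ is an eigenvalue of $X$, then $1-x$ is a nonzero eigenvalue of $V_{\Omega^c}V_{\Omega^c}^*$, and hence of $P_{\Omega^c}$. These bounds together give (d).

For the last assertion, take $q=\lceil\mu^{-1/3}\log^{2/3}n\rceil\ge\log n$ and $\epsilon=C_1(\log n/q)^2$. Both $\Delta_q$ and $\epsilon$ are $O((\mu\log n)^{2/3})$. By concavity of the logarithm,
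$$q\log(1+2\sqrt\epsilon)\ge\log n\cdot\log(1+2\sqrt{C_1}).$$
A large constant $C_1$ gives the stated probability. ∎

*Proof of Lemma 2.5.* Put $R=B^*A/\sqrt a$ and $L=B^*B/a$. By (5.3),
$$X=pI+\gamma(R+R^*)+(1-2p)aL .$$
By (5.2), $\|BB^*-aI\|\le\delta a$ on the pairs $(j,S)$ with $|S|\le k-1$. Since $\|A\|\le1$, the operators $R,R^*,L$ have norm at most $2$ on $\mathcal H_{k-1}$. On the same space,
$$LR=a^{-3/2}B^*(BB^*)A=R+O(\delta),\qquad R^*R=a^{-1}A^*(BB^*)A=I-aL+O(\delta).$$

Fix a unit vector $x\in\mathbb C^d$ and put $f_s=R^sx$, which is homogeneous of degree $s$. We have $Lf_0=R^*f_0=0$. For $1\le s\le k-1$, the identities above give, up to errors of norm $O_k(\delta)$,
$$Lf_s=f_s,\qquad R^*f_1=f_0,\qquad R^*f_s=(1-a)f_{s-1}\quad(s\ge2).$$
Hence, up to errors in $\mathcal H_{s}$ of norm $O_k(\delta(p+a))$,
$$Xf_0=pf_0+\gamma f_1,\qquad Xf_1=\gamma f_0+bf_1+\gamma f_2,$$
$$Xf_s=\gamma(1-a)f_{s-1}+bf_s+\gamma f_{s+1}\qquad(2\le s\le k-1).$$
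The tridiagonal matrix of this recursion is conjugate to $\mathcal J_{p,a}$ by a diagonal matrix fixing $e_0$. Its entries, and the norm of $X$ on $\mathcal H_{k-1}$, are $O(p+a)$. Iterating $k$ times and using $\langle x,f_s\rangle=1_{\{s=0\}}$, we obtain
$$\langle x,X^kx\rangle=(\mathcal J_{p,a}^k)_{00}+O_k\big(\delta(p+a)^k\big).$$
Now apply (5.1). ∎

*Proof of Theorem 2.6.* Fix $\epsilon>0$. Since $q/\log n\to\infty$, the failure probability in Corollary 2.2 is $O(n^{-2})$. This gives all the bounds that exclude eigenvalues. In the boundary cases $p=\alpha$ and $p+\alpha=1$, the corresponding bound is trivial because $\lambda_-=0$ or $\lambda_+=1$.

For the reverse bounds, Lemma 2.5 shows that the mean spectral distribution of $X$ converges to $\nu_{p,\alpha}$. Let $h\ge0$ be a nonzero smooth function supported in $(\lambda_-,\lambda_+)$. By (2.1), $d^{-1}\mathbb E\operatorname{tr}h(X)$ has a positive limit. By (5.4) and the bounded differences inequality, $\operatorname{tr}h(X)=0$ has probability at most $e^{-c'n}$ for some $c'>0$. Taking finitely many such functions shows that every point of $[\lambda_-,\lambda_+]$ is within $\epsilon$ of an eigenvalue in $(0,1)$, except with exponentially small probability.

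For sets of prescribed size $k$, use the sampling probability $k/n$ and condition on $|\Omega|=k$. This event has probability at least $1/(n+1)$, so the failure probabilities still tend to zero. Finally, if the norms are equal and $\mu\log n\to0$, take $q=\lceil\sqrt{\log n/\mu}\,\rceil$. ∎

*Proof of Proposition 2.7.* Let $F$ be the unitary Fourier matrix of order $m^2$, and put
$$P_0=\frac12\begin{pmatrix}I&F\\F^*&I\end{pmatrix}.$$
This is a projection with diagonal $1/2$ and largest off-diagonal entry $1/(2m)$ in modulus. The indicator $z$ of the multiples of $m$ satisfies $Fz=F^*z=z$. So $P_0$ fixes $(z,z)$, which has $2m$ nonzero coordinates.

Let $P$ be the direct sum of $\lceil mp^{-2m}\rceil$ copies of $P_0$. As $m\to\infty$, we have $\log n\sim2m\log(1/p)$, and so $\mu\log n\to\log(1/p)$. With probability at least $1-e^{-m}$, the set $\Omega$ contains the support of $(z,z)$ in some block. In that case $\|P_\Omega\|=1$. ∎

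### 5.2 Proofs for Section 3

*Proof of Theorem 3.1.* By (5.1) and (5.3), the moment is a sum, over $i\in[d]$ and over words $w$ of length $2q$ in the three operators of (5.3), of the terms $\langle e_i,we_i\rangle$. The shape of a word is the path of successive degrees. A word contributes only if its shape starts and ends at $0$, stays nonnegative, and has no level step at height $0$. Such a path stays at height at most $q$.

By (5.2), $\|B\|\le\sigma_C$ on $\mathcal H_q$. Also
$$\|D_1Af\|^2\le\sum_S\sum_jp_j|v_j^*f_S|^2\le\sigma_R^2\|f\|^2,\qquad\|D_2\|\le1 .$$
Each up or down step therefore has norm at most $\sigma_C\sigma_R$, and each level step has norm at most $\sigma_C^2$. The product of these bounds is exactly the weight of the same path in $(\mathcal M^{2q})_{00}$. Summing over shapes gives the first inequality. The second follows from $\|\mathcal M\|\le2\sigma_C\sigma_R+\sigma_C^2$, and the tail bound from Markov's inequality. ∎

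In the remaining proofs, $n=N\lceil\log^2d\rceil$ and $q=\lceil\log^2d\rceil$. Let $\Omega\subset[n]$ be an independent Bernoulli sample of mean size $N\pm N^{2/3}$. Given $|\Omega|$, the selected vectors are i.i.d. With probability tending to one, $|\Omega|-N$ is $o(d)$ and has the chosen sign. The eigenvalues increase when vectors are added, and (5.4) controls the empirical distribution. It therefore suffices to prove the claims for $N^{-1}\sum_{i\in\Omega}Y_iY_i^*$, with either sign.

*Proof of Lemma 3.4.* Condition on a sample with the four stated properties. Let $M=n^{-1}\sum_{i\in G}Y_iY_i^*$. The vectors $v_i=n^{-1/2}M^{-1/2}Y_i$, $i\in G$, form a Parseval frame. Since $M=I+o(1)$ and $q/\log^3d\to0$, Gershgorin's theorem shows that both $\underline\alpha_q$ and $\overline\alpha_q$ equal $(1+o(1))a$, where $a=d/n$. The sampling probability satisfies $p\to0$ and $a/p\to y$. Hence
$$p^{-1}\mathcal I(p,\overline\alpha_q)\to\big[(1-\sqrt y)_+^2,\ (1+\sqrt y)^2\big].$$
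By Theorem 2.1, with probability tending to one the spectrum of $X/p$ lies within $o(1)$ of this interval.

The entries of $\mathcal J_{p,a}/p$ converge to those of the Jacobi matrix with diagonal $(1,1+y,1+y,\dots)$ and off-diagonal $\sqrt y$. The spectral measure of that matrix is the Marchenko–Pastur law. By Lemma 2.5, the mean spectral distribution of $X/p$ converges to this law. For $h$ of bounded variation, (5.4) and the Efron–Stein inequality give
$$\operatorname{Var}\operatorname{tr}h(X/p)\le np\|h\|_{\rm TV}^2=O(d).$$
So the empirical distribution converges in probability.

The ordered eigenvalues of $N^{-1}\sum_{i\in\Omega\cap G}Y_iY_i^*$ equal those of $X/p$ up to factors $1+o(1)$. Restoring the indices in $\Omega\setminus G$ adds a positive semidefinite matrix whose expected rank is at most $p\delta_dn=o(d)$. This preserves the limiting distribution and the lower bound on $\lambda_{\min}$. If $G=[n]$, nothing is added, so the upper bound on $\lambda_{\max}$ is preserved too. The opposite bounds on both extreme eigenvalues follow from the limiting distribution. ∎

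*Proof of Theorem 3.2(i).* Choose $\epsilon_d\to0$, with $\epsilon_d\le1$, such that $\mathbb P\{\,||Y|^2-d|>\epsilon_dd\,\}\to0$. Construct $G$ sequentially, accepting $i$ if
$$\big||Y_i|^2-d\big|\le\epsilon_dd\qquad\text{and}\qquad|Y_j^*Y_i|\le d/\log^3d\quad\text{for all accepted }j<i .$$
Let $\mathcal F_i$ be generated by $Y_1,\dots,Y_i$. Accepted vectors have squared length at most $2d$, so Markov's inequality gives
$$\mathbb P\{i\notin G\mid\mathcal F_{i-1}\}\le\beta_d:=\mathbb P\big\{\big||Y|^2-d\big|>\epsilon_dd\big\}+n\kappa(2d)^{1+\eta/2}\Big(\frac{\log^3d}d\Big)^{2+\eta}\to0 .$$
In particular, $\mathbb E|G^c|=o(n)$. By Hölder's inequality, the matrices $M_i=Y_iY_i^*1_{\{i\in G\}}$ satisfy
$$\big\|I-\mathbb E[M_i\mid\mathcal F_{i-1}]\big\|\le\kappa^{2/(2+\eta)}\beta_d^{\eta/(2+\eta)}\to0 .$$
Together with (3.1), this verifies the hypotheses of Lemma 3.4. ∎

*Proof of Theorem 3.2(ii).* By (i), only the upper bound is needed. Let $\kappa_4=\sup_{d,u}\mathbb E|u^*Y|^4<\infty$ and $\widetilde Y_i=Y_i1_{\{|Y_i|^2\le2d\}}$. Each statement below holds with probability tending to one.

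*Step 1: the large sample.* By (3.1), $\|\sum_{i\le n}\widetilde Y_i\widetilde Y_i^*\|\le(1+o(1))n$.

Join $i\neq j$ by an edge if $|\widetilde Y_i^*\widetilde Y_j|>d^{15/16}$. Given $\widetilde Y_j$, the edges at $j$ are independent, and each has probability at most $4\kappa_4d^{-7/4}$. The expected number of paths with two edges is thus $O(n^3d^{-7/2})=o(1)$, so the graph is a matching. By Gershgorin's theorem, every $\Lambda\subset[n]$ satisfies
$$\max_{S\subset\Lambda,\,|S|\le q}\Big\|\sum_{i\in S}\widetilde Y_i\widetilde Y_i^*\Big\|\le\max_{i\in\Lambda}|\widetilde Y_i|^2+\max_{i\ne j\in\Lambda}|\widetilde Y_i^*\widetilde Y_j|+qd^{15/16}.\tag{5.6}$$
For large $d$, the right side is at most $5d$.

*Step 2: an intermediate sample.* Fix $K\ge2$, and let $\Lambda\subset[n]$ be an independent Bernoulli sample of mean size $KN$. Apply Theorem 3.1 conditionally on the vectors, with $\sigma_R^2\le(1+o(1))KN$ and $\sigma_C^2\le5d$. This gives
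$$\Big\|\sum_{i\in\Lambda}\widetilde Y_i\widetilde Y_i^*\Big\|\le(1+o(1))\big(\sqrt{KN}+\sqrt{5d}\big)^2 .$$
For every $\epsilon>0$, the expected number of $i\in\Lambda$ with $|Y_i|^2>(1+\epsilon)d$ tends to zero. In particular, $\widetilde Y_i=Y_i$ on $\Lambda$. By uniform integrability,
$$\mathbb P\big\{|\widetilde Y_1^*\widetilde Y_2|>\epsilon d\big\}\le\sup_{|u|=1}\mathbb P\big\{|u^*Y|>\epsilon\sqrt{d/2}\big\}=o(d^{-2}).$$
The expected number of pairs in $\Lambda$ is $O(d^2)$. Hence, for this $\Lambda$, the right side of (5.6) is at most $(1+o(1))d$.

*Step 3: the final sample.* Obtain $\Omega$ by keeping each element of $\Lambda$ with probability $(N+N^{2/3})/(KN)$. Then $\Omega$ is a Bernoulli sample of $[n]$ with mean size $N+N^{2/3}$. Apply Theorem 3.1 conditionally on $\Lambda$ and the vectors, now with
$$\sigma_R\le(1+o(1))\big(\sqrt N+\sqrt{5d/K}\big),\qquad\sigma_C\le(1+o(1))\sqrt d .$$
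We obtain
$$\frac1N\Big\|\sum_{i\in\Omega}Y_iY_i^*\Big\|\le\big(1+\sqrt{5y/K}+\sqrt y\big)^2+o(1).$$
Since $K$ is arbitrary, the proof is complete. ∎
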